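\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The formal principle for fibers]{The formal principle for fibers of proper holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a compact analytic subset of a complex manifold $X$ which is cut out by finitely many formal functions along $A$. We show that every formal map from the completion of $X$ along $A$ to a complex manifold can be approximated to any order by holomorphic maps. It follows that $A$ is a fiber of a proper holomorphic map, and that Grauert's formal principle holds for every fiber of every proper holomorphic map defined on a manifold. The map need not be flat, projective or bimeromorphic. We deduce a sufficient condition for the formal principle in terms of a seminegative normal bundle. For rational curves which are not free, we determine exactly which normal bundles force the formal principle.
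\end{abstract}

\maketitle

\section{Introduction}

Neighborhoods of a compact analytic set are usually compared in two steps. One first matches them order by order, which is a problem about coherent cohomology. Then one has to pass from power series to holomorphic maps. The second step is the subject of Grauert's formal principle.

Let $A$ be a compact analytic subset of a complex manifold $X$, with ideal sheaf $\II$, and put $A_k=(A,\OO_X/\II^{k+1})$. A \emph{formal map} $\hat\varphi$ along $A$ to a complex manifold $Z$ is a compatible sequence of holomorphic maps $\varphi_k:A_k\to Z$. For $Z=\C$ we speak of a \emph{formal function}. A \emph{formal isomorphism} to a second such pair $(X',A')$ is a compatible sequence of isomorphisms $A_k\to A'_k$. The pair $(X,A)$ satisfies the \emph{formal principle} if for every formal isomorphism and every $k$ there is a biholomorphism of germs $(X,A)\to(X',A')$ which agrees with it on $A_k$.

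Three situations have received most of the attention.

The first is that of a positive normal bundle. Here formal isomorphisms converge, by Commichau and Grauert \cite{CoGr} and Hirschowitz \cite{Hi}. For globally generated normal bundles, Hwang \cite{Hw} proved the formal principle for general deformations of $A$ under a separation hypothesis; see also \cite{HoHw}.

The second is that of a flat normal bundle. Here the principle can fail, as Arnold \cite{Arn} discovered for elliptic curves. See \cite{LTT,PeTh,FiTo} for recent work.

In the third situation $A$ is contracted by a holomorphic map. The classical results are these:

\begin{thm}\label{thm:known}
The formal principle holds if
\begin{enumerate}
\item $A$ is exceptional, or more generally is the whole exceptional set of a modification {\rm(\cite{Gr,HiRo,Ar2,An,Ko1})}, or
\item $A$ is a fiber of a flat proper holomorphic map {\rm(}Hirschowitz, see \cite[Theorem 2.2]{Ko2}{\rm)}.
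\end{enumerate}
\end{thm}

These are the two extreme cases of one question: \emph{does the formal principle hold for every fiber of a proper holomorphic map?} Examples in between are a single fiber of the resolution of a non-isolated singularity, or a fiber of excess dimension in a fibration. The arguments for (1) need a formal isomorphism along the entire exceptional set. The argument for (2) applies Artin's approximation theorem in a Douady space, which sees only flat families. To our knowledge the question has remained open, as has the related case of normal bundles that have both trivial and negative directions. We answer it here, and we need the map only formally.

\begin{defn}\label{def:cut}
We say that $A$ is \emph{cut out by formal functions} if there are formal functions $\hat f_1,\dots,\hat f_r$ vanishing on $A$, and an integer $\nu\ge1$, such that the ideal they generate in $\OO_X/\II^{\nu+1}$ contains $\II^\nu/\II^{\nu+1}$.
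\end{defn}

Our method resembles Ruppenthal's treatment of the $\dq$-equation near a regular exceptional divisor $A$ \cite{Ru}. He twists the Dolbeault complex by powers of $\II$, so that division by a defining function becomes harmless and the equation extends across $A$. Expansion along the normal bundle $N$ then confines the obstructions to finitely many groups $H^q(A,\OO(N^{-\mu}))$. In \cite{Ru} the formal principle is an input. Here it is the conclusion. We use such expansions in Sections 7 and 8, although no theorem of \cite{Ru} is needed.

The strategy is as follows. Represent $\hat f$ by a smooth map $f$ such that $\dq f$ vanishes to infinite order on $A$. In place of a power of $\II$, twist the Dolbeault complex by the Koszul complex of $f-x$, where $x\in\C^r$ is a parameter. The failure of $f$ to be holomorphic is removed by dividing by powers of $|f|^2$. This gives a formal deformation, in $x$, of a complex which is exact outside a compact set. Its obstruction spaces are finite-dimensional, whether or not the fibers of $f$ form a flat family. So the deformation can be replaced by a convergent one, and the support of the latter is the graph of a holomorphic map. Adding the equations of the graph of $\hat\varphi$ leads to our main result:

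\begin{thm}\label{thm:approx}
Let $A$ be a compact analytic subset of a complex manifold $X$ which is cut out by formal functions. Let $\hat\varphi$ be a formal map along $A$ to a complex manifold $Z$. Then for every $l$ there is a holomorphic map $\Phi$ from a neighborhood of $A$ to $Z$ with $\Phi|_{A_l}=\varphi_l$.
\end{thm}

\begin{thm}\label{thm:fiber}
For a compact analytic subset $A$ of a complex manifold $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $A$ is cut out by formal functions;
\item[(b)] $A$ is a fiber of a proper holomorphic map from a neighborhood of $A$ to a complex space.
\end{enumerate}
If they hold, then $(X,A)$ satisfies the formal principle.
\end{thm}

The implication from (a) to (b) is a counterpart, for a single fiber of an arbitrary map, of the theorems of Artin \cite{Ar2} and Bingener \cite{Bi} on the convergence of formal modifications.

Now let $A$ be a submanifold with normal bundle $N$. We call $N^*$ \emph{semiample} if, for some $\mu>0$, the sections of $S^\mu N^*$, regarded as functions on $N$, have no common zero outside the zero section. This includes ample and globally generated bundles.

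\begin{thm}\label{thm:normal}
Let $A\subset X$ be a compact submanifold such that $N^*$ is semiample. Assume that
\begin{enumerate}
\item $H^1(A,\OO(S^\mu N^*))=0$ for all large $\mu$, or
\item $(X,A)$ is formally isomorphic to the zero section in $N$.
\end{enumerate}
Then $A$ is a fiber of a proper holomorphic map on a neighborhood, and the formal principle holds. In case {\rm(2)}, $A$ has a holomorphic tubular neighborhood.
\end{thm}

In (1), semiample cannot be weakened to nef, by Arnold's example. The vanishing cannot be dropped either, because of elliptic curves with trivial normal bundle \cite{LTT}.

For rational curves which are not free, that is, whose normal bundle has a negative summand, the condition is also necessary:

\begin{thm}\label{thm:curves}
Let $N=\OO(a_1)\oplus\dots\oplus\OO(a_{n-1})$ on $\PP^1$, with at least one $a_i<0$. The formal principle holds for all embeddings of $\PP^1$ with normal bundle $N$ if and only if no $a_i$ is positive.
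\end{thm}

For instance, in threefolds it holds for all $(0,-2)$-curves and fails for some $(1,-3)$-curves.

Several tools are borrowed. Twisted Koszul complexes go back to Toledo and Tong \cite{ToTo}, and their Dolbeault form is that of Block \cite{Bl}. The reduction to finitely many equations is Kuranishi's, in the form given in \cite{GoMi}. Applying Artin's theorem on a deformation space is Hirschowitz's idea. The examples for Theorem \ref{thm:curves} rest on an irregular singular differential equation, as do the divergent CR-equivalences of Kossovskiy and Shafikov \cite{KoSh}.

Sections 2 to 5 develop the tools, and Theorem \ref{thm:approx} is proved in Section 6. Section 7 contains the proofs of Theorems \ref{thm:fiber} and \ref{thm:normal}. Section 8 treats rational curves, and we end with a remark on normal spaces.

\section{Division by Formal Functions}

In Sections 2 to 6 we work under the hypotheses of Theorem \ref{thm:approx}. We may assume that $A$, $X$ and $Z$ are connected and that $A\neq X$. Put $n=\dim X$, fix hermitian metrics, and let $\rho=\dist(\cdot,A)$. A smooth object is \emph{flat} along a closed set if all its derivatives vanish there.

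Let $\hat g$ be a formal function. On a Stein open set it is represented modulo $\II^{k+1}$ by holomorphic functions $g_k$. The $k$-jets of the $g_k$ along $A$ form a Whitney field of class $C^\infty$. By Whitney's extension theorem \cite[Chapter I]{Ma} there is a smooth function $g$ such that, for every $k$, the derivatives of $g-g_k$ of order $\le k$ vanish on $A$. It is unique up to a flat function, so the local choices can be patched by a partition of unity. We call $g$ a \emph{smooth representative} of $\hat g$. The form $\dq g$ is flat along $A$.

The same works for $\hat\varphi$ in charts of $Z$. To patch, embed $Z$ smoothly in a euclidean space, average, and apply a tubular retraction. Thus, on a neighborhood $U$ of $A$, we obtain smooth representatives
$$f:U\to\C^r,\qquad \varphi:U\to Z$$
of $\hat f=(\hat f_1,\dots,\hat f_r)$ and $\hat\varphi$.

\begin{lem}\label{lem:div}
After shrinking $U$, the following hold.
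\begin{enumerate}
\item There are constants $c,C,\gamma'>0$ with $c\rho^{\gamma'}\le|f|\le C\rho$.
\item If a smooth function $v$ on an open subset of $U\times Z$ is flat along $A\times Z$, then every $v/|f|^{2j}$, extended by zero, is smooth and flat along $A\times Z$.
\item For every $l$ there is a $k$ such that each holomorphic map $\Phi$ near $A$ with $\dist(\Phi,\varphi)=O(\rho^k)$ satisfies $\Phi|_{A_l}=\varphi_l$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $A$ by finitely many open sets on which $\II$ is generated by a tuple $u$. By the {\L}ojasiewicz inequality \cite[Chapter IV]{Ma} we may assume $\rho^\gamma\lesssim|u|$ for one integer $\gamma\geq 1$.

Let $g$ represent $\hat f$ locally modulo $\II^{\gamma\nu+1}$. By Nakayama's lemma the components of $g$ generate an ideal containing $\II^\nu$ near $A$. Hence $|g|\gtrsim\rho^{\gamma\nu}$, while $|f-g|\lesssim\rho^{\gamma\nu+1}$. This gives the lower bound in (1), and the upper bound holds since $f=0$ on $A$.

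Each derivative of $|f|^{-2j}$ grows at most like a power of $1/\rho$, and each derivative of $v$ is locally $O(\rho^k)$ for all $k$. This gives (2).

For (3) take $k=\gamma(l+n)$, and let $g$ represent $\hat\varphi$ in a chart modulo $\II^{k+1}$. Then $|\Phi-g|\lesssim\rho^k\lesssim|u|^{l+n}$. By the Brian\c{c}on--Skoda theorem \cite{BrSk}, a holomorphic germ in $n$ variables satisfying this estimate lies in $(u)^{l+1}$.
\end{proof}

\section{A Twisted Dolbeault Complex along the Graph}

We first write down equations for the graph of $\varphi$. Cover $A$ by finitely many open sets $U_i$ such that $\varphi(\overline{U_i})$ lies in the domain of a chart $\psi_i$ of $Z$. Shrink $U$ so that there is a partition of unity $\chi_i$ on $U$ subordinate to this cover. Let $V=\varphi^*TZ$, a smooth complex vector bundle. For $z$ near $\varphi(p)$ put
$$\sigma(p,z)=\sum_i\chi_i(p)\,(d_{\varphi(p)}\psi_i)^{-1}\big(\psi_i(z)-\psi_i(\varphi(p))\big)\in V_p .$$
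This is holomorphic in $z$. At $z=\varphi(p)$ it vanishes, and its differential in $z$ is the identity. So, after shrinking $U$ again, there is a neighborhood $W\subset U\times Z$ of the graph of $\varphi$ which $\sigma$ maps diffeomorphically, and biholomorphically on fibers, onto a bundle of small balls in $V$. By Taylor's formula we may also assume that, over $U_i$,
\begin{equation}\label{eq:Gi}
\sigma=G_i\cdot\big(\psi_i(z)-\psi_i(\varphi(p))\big),
\end{equation}
where $G_i(p,z)$ is invertible, smooth, and holomorphic in $z$.

We pull $V$ and $f$ back to $W$. In this section, flat means flat along $W\cap(A\times Z)$. For $x\in\C^r$ consider the section
$$\tau(x)=(\sigma,\,f-x)\quad\text{of}\quad V\oplus\C^r .$$
The zero set of $\tau(0)$ is the compact set $K=\{(p,\varphi(p)):p\in A\}$.

Let $E^{-j}=\Lambda^j(V\oplus\C^r)^*$ and $E=\bigoplus_j E^{-j}$. Contraction with a section $s$ is denoted by $\iota_s$ and has degree one. The algebra
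$$\g=\Omega^{0,*}(W,\End E)$$
is graded by total degree, and all brackets are graded commutators. A \emph{superconnection} is an operator $D$ on $\Omega^{0,*}(W,E)$ which is the sum of a degree preserving $(0,1)$-connection on $E$ and an element of $\g^1$. We write $D=D_0+D_1+\cdots$, where $D_q$ raises the form degree by $q$. The square $D^2$ belongs to $\g^2$ and satisfies the Bianchi identity $[D,D^2]=0$.

\begin{thm}\label{thm:super}
There are a superconnection $D(0)$ and a formal power series $\alpha(x)\in\g^1[[x]]$ without constant term such that $D(x)=D(0)+\alpha(x)$ satisfies
$$D(x)^2=0,\qquad D_0(x)=\iota_{\tau(x)} .$$
\end{thm}

\begin{proof}
\emph{Step 1: the equations of the graph, up to flat errors.}
Let $\cA^q$ be the space of smooth $(0,q)$-forms on $W$ which involve only the differentials $d\bar p_j$ and whose coefficients are holomorphic in $z$. This notion also makes sense for forms with values in bundles pulled back from $U$.

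Over $U_i$, let $\nabla_i$ be the $(0,1)$-connection on $V$ which annihilates the frame $G_i$. In a frame pulled back from $U_i$, its connection matrix has entries in $\cA^1$. By \eqref{eq:Gi}, $\nabla_i\sigma=-G_i\,\dq(\psi_i\circ\varphi)$ is flat. The connection $\nabla=\sum\chi_i\nabla_i$ inherits both properties.

We construct a derivation
$$D'=\iota_\sigma+\nabla+D'_2+\dots+D'_n$$
of the graded commutative algebra $\Omega^{0,*}(W,\Lambda V^*)$ whose square is flat. Below, $v$ denotes a section of $V^*$ pulled back from $U$. The term $D'_q$ will annihilate scalar forms and send $v$ into $\cA^q\otimes\Lambda^qV^*$.

Let $q\ge2$, suppose that the terms of form degree less than $q$ have been chosen, and let $R$ be the square of their sum. It is a derivation which annihilates scalar forms, and $R_qv\in\cA^q\otimes\Lambda^{q-1}V^*$. Assume that $R_i$ is flat for $i<q$. This is true for $q=2$, because $R_0=0$ and $R_1=\pm\iota_{\nabla\sigma}$. The Bianchi identity shows that $[\iota_\sigma,R_q]$ is flat. Since $R_q$ annihilates the function $\iota_\sigma v$, it follows that $\iota_\sigma R_qv$ is flat.

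Use $\zeta=\sigma$ as fiber coordinate on $W$. Elements of $\cA^q\otimes\Lambda^jV^*$ then become families of holomorphic $j$-forms on balls, and $\iota_\sigma$ becomes contraction with the Euler vector field. Let $m_t(\zeta)=t\zeta$, and for $j\ge1$ put
$$T\omega=\int_0^1 d_\zeta(m_t^*\omega)\,\frac{dt}{t}.$$
Cartan's formula gives
$$\omega-\iota_\sigma T\omega=\int_0^1d_\zeta\big(m_t^*\iota_\sigma\omega\big)\,\frac{dt}{t}.$$
Both integrands are smooth up to $t=0$. If $\iota_\sigma\omega$ is flat, then so is the last integral.

Now define $D'_qv=-TR_qv$. This is linear over $C^\infty(U)$, so it defines a derivation of the required kind. Adding it does not change $R_i$ for $i<q$, and it replaces $R_qv$ by the flat form $R_qv-\iota_\sigma TR_qv$. As $\cA^q=0$ for $q>n$, the induction ends with $(D')^2$ flat.

\emph{Step 2: removal of the flat errors.}
Let $e_1,\dots,e_r$ be the standard basis of $(\C^r)^*$. Extend $D'$ to a derivation $D(x)$ of $\Omega^{0,*}(W,E)$ by $D(x)e_j=f_j-x_j$. Then $D_0(x)=\iota_{\tau(x)}$. Moreover $D(x)^2$ is flat, since it equals $(D')^2$ on $V^*$ and sends $e_j$ to $\dq f_j$.

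Outside $A\times Z$ consider the operator
$$h(x)=\frac{\sum_j\bar f_j\,e_j\wedge}{|f|^2-\sum_j\bar f_jx_j},$$
expanded as a power series in $x$. It satisfies $[\iota_{\tau(x)},h(x)]=1$. Each of its coefficients is a smooth operator divided by a power of $|f|^2$. By Lemma \ref{lem:div}, multiplication by $h(x)$ preserves the space of series in $\g[[x]]$ with flat coefficients.

Suppose that $R=D(x)^2$ has flat coefficients and that $R_i=0$ for $i<q$, where $q\ge1$. The Bianchi identity gives $[\iota_{\tau(x)},R_q]=0$. Therefore $[\iota_{\tau(x)},hR_q]=R_q$, first outside $A\times Z$ and then everywhere by continuity. Replace $D(x)$ by $D(x)-hR_q$. The part of form degree zero is unchanged. The new square again has flat coefficients, and it vanishes in form degrees $\le q$. After finitely many steps it is zero.
\end{proof}

\section{Finiteness of the Twisted Cohomology}

Put $d=[D(0),\cdot\,]$. Then $(\g,d)$ is a differential graded algebra, and $D(x)^2=0$ becomes the Maurer--Cartan equation
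\begin{equation}\label{eq:MC}
d\alpha+\alpha^2=0 .
\end{equation}
Choose a smoothly bounded open set $B$ with $K\subset B\subset\subset W$. Let $L$ be the space of $\End E$-valued $(0,*)$-forms $a$ on $\overline B$ such that both $a$ and $da$ are of class $C^1$. With the norm $\|a\|_{C^1}+\|da\|_{C^1}$ it is a graded Banach space, on which $d$ and the product are bounded.

We impose no boundary condition, and $B$ need not be pseudoconvex. This causes no harm, because the twisted complex is algebraically contractible near the boundary.

\begin{thm}\label{thm:split}
There are bounded operators $G$ of degree $-1$ and $\Pi$ of degree $0$ on $L$ such that $\Pi$ has finite rank and
$$dG+Gd=1-\Pi,\qquad d\,\Pi=\Pi\, d=0 .$$
\end{thm}

\begin{proof}
On $W\setminus K$ let $h_0$ be exterior multiplication by the covector $\langle\cdot,\tau(0)\rangle/|\tau(0)|^2$. Then $dh_0$ is the identity plus terms of positive form degree. So it is invertible, and $\eta=h_0(dh_0)^{-1}$ satisfies $d\eta=1$. Choose $\chi\in C^\infty_{cpt}(B)$ equal to $1$ near $K$, and put
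$$\eta'=(1-\chi)\eta,\qquad u=1-d\eta' .$$
Then $u\in\g^0$ has compact support in $B$, we have $du=0$, and
\begin{equation}\label{eq:outer}
d(\eta'a)+\eta'da=a-ua\qquad\text{for all } a\in L .
\end{equation}

In local frames $d$ is $\dq$ plus an operator of order zero, so $(\g,d)$ is an elliptic complex. Let $Q$ be a properly supported parametrix of $dd^*+d^*d$ on $W$. It commutes with $d$ up to a smoothing operator. Hence $P=d^*Q$ is a pseudodifferential operator of order $-1$ with $dP+Pd=1-S$, where $S$ is smoothing. For $a\in L$ extend $ua$ by zero and define
$$Ha=\eta'a+P(ua)|_{\overline B},\qquad Ca=S(ua)|_{\overline B}.$$
Together with \eqref{eq:outer} we obtain
\begin{equation}\label{eq:param}
dH+Hd=1-C .
\end{equation}
Since $P$ maps $C^{1/2}_{cpt}$ continuously to $C^{3/2}_{loc}$, the operator $H$ is bounded in the $C^1$-norm. By \eqref{eq:param} it is then bounded on $L$. The operator $C$ is compact on $L$, and it commutes with $d$ by \eqref{eq:param}.

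The Riesz decomposition for $1-C$ splits $L$ into closed subcomplexes $L'\oplus L''$, where $L'$ is finite-dimensional and $1-C$ is invertible on $L''$. On $L''$ let $\Pi=0$, and let $G$ be $H(1-C)^{-1}$ followed by the projection to $L''$. On $L'$ choose $G$ and $\Pi$ by linear algebra.
\end{proof}

\section{Convergent Solutions of the Maurer--Cartan Equation}

We use Artin's theorem \cite{Ar1} in the following form. Let $o$ be a germ at $0$ of a holomorphic map between finite-dimensional vector spaces, and let $\hat\xi(x)$ be a formal power series without constant term such that $o(\hat\xi)=0$. Then for each $k$ there is a convergent solution congruent to $\hat\xi$ modulo $(x)^k$.

\begin{lem}\label{lem:MC}
Let $\alpha\in L^1[[x]]$ be a solution of \eqref{eq:MC} without constant term, and let $k\geq1$. Then there is a holomorphic map $\beta$ from a neighborhood of $0\in\C^r$ to $L^1$ which solves \eqref{eq:MC} and is congruent to $\alpha$ modulo $(x)^k$.
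\end{lem}

\begin{proof}
For small $\xi\in\Pi L^1$ the implicit function theorem gives a unique small solution $a=\kappa(\xi)$ of
$$a=\xi-G(a^2),$$
and $\kappa$ is holomorphic. Put $o(\xi)=\Pi(\kappa(\xi)^2)$ and $\omega=da+a^2$. Since $d\xi=0$ and $d(a^2)=\omega a-a\omega$, Theorem \ref{thm:split} yields
$$\omega=o(\xi)+G(\omega a-a\omega).$$
So $\kappa(\xi)$ solves \eqref{eq:MC} whenever $\xi$ is small and $o(\xi)=0$.

Invertible elements $g$ of degree zero act on the solutions of \eqref{eq:MC} by
$$g\cdot a=gag^{-1}-(dg)g^{-1}.$$
If $\gamma$ is homogeneous of order $j\ge1$ in $x$, then $1+\gamma$ changes $\alpha$ by $-d\gamma$ and terms of higher order. Take for $\gamma$ the image under $G$ of the term of order $j$ in $\alpha$. Because $dGd=d$, the new term of order $j$ is annihilated by $dG$. Proceeding by induction on $j$, we find $g\in L^0[[x]]$ with $g(0)=1$ such that $\alpha'=g\cdot\alpha$ satisfies $dG\alpha'=0$. Put $\hat\xi=\Pi\alpha'$. Then
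$$\alpha'=\Pi\alpha'+Gd\alpha'=\hat\xi-G(\alpha'^2).$$
This equation determines $\alpha'$ recursively, so $\alpha'=\kappa(\hat\xi)$. Moreover $o(\hat\xi)=-\Pi\, d\alpha'=0$.

Artin's theorem provides a convergent $\xi(x)\equiv\hat\xi$ modulo $(x)^k$ with $o(\xi(x))=0$. Let $g_k$ be the Taylor polynomial of $g$ of degree $k-1$. Then $\beta=g_k^{-1}\cdot\kappa(\xi(x))$ has the required properties.
\end{proof}

\section{Approximation of Formal Maps (Theorem \ref{thm:approx})}

Given $l$, choose $k\ge2$ as in Lemma \ref{lem:div}(3). Apply Lemma \ref{lem:MC} to the restriction to $\overline B$ of the series $\alpha$ from Theorem \ref{thm:super}. We obtain superconnections
$$\wt D(x)=D(0)+\beta(x),\qquad \wt D(x)^2=0,$$
with $C^1$ coefficients, depending holomorphically on small $x$.

The component $E^{-1}\to E^0=\C$ of $\wt D_0(x)$ is given by a section $\wt\tau(p,z,x)$ of $V\oplus\C^r$. It is of class $C^1$ and holomorphic in $x$, and
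\begin{equation}\label{eq:close}
\wt\tau=(\sigma,\,f-x)+O(|x|^k)
\end{equation}
in $C^1(\overline B)$. The part of form degree one in $\wt D^2=0$ reads $[\wt D_1,\wt D_0]=0$. Here $\wt D_1$ is a $(0,1)$-connection on each $E^{-j}$. Apply this identity to a local frame of $E^{-1}$. It shows that $\dq$ of each component of $\wt\tau$, taken in the variables $(p,z)$, is a linear combination of the components of $\wt\tau$. Consequently,
\begin{equation}\label{eq:linear}
\text{the differential of $\wt\tau$ is $\C$-linear at each zero of $\wt\tau$.}
\end{equation}

By \eqref{eq:close}, $\wt\tau$ vanishes on $K\times\{0\}$, and its differential with respect to $(z,x)$ is invertible there. So, near this compact set, the zeros of $\wt\tau$ form a $C^1$ manifold whose projection to $X$ is a local diffeomorphism. The projection is injective on $K\times\{0\}$, hence on a neighborhood of it. Thus the zero set is the graph of a $C^1$ map
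$$(\Phi,F):U'\to Z\times\C^r,$$
where $U'$ is a neighborhood of $A$ and $F=0$ on $A$. By \eqref{eq:linear} the differential of this map is $\C$-linear, so the map is holomorphic.

On the graph, \eqref{eq:close} gives
$$|\sigma(p,\Phi(p))|+|f(p)-F(p)|\lesssim|F(p)|^k .$$
As $k\ge2$, this implies $|F|\le2|f|\lesssim\rho$ near $A$. Therefore $\dist(\Phi,\varphi)=O(\rho^k)$, and $\Phi|_{A_l}=\varphi_l$ by Lemma \ref{lem:div}(3). This proves Theorem \ref{thm:approx}.

\section{Sufficient Conditions for the Formal Principle (Theorems \ref{thm:fiber} and \ref{thm:normal})}

We begin with Theorem \ref{thm:fiber}. If (b) holds, embed the target locally in some $\C^r$, with the image of $A$ at the origin. The components of the map cut out $A$ by R\"uckert's Nullstellensatz, so (a) holds.

Conversely, assume (a). Theorem \ref{thm:approx}, applied to $\hat f$, gives a holomorphic map $F$ to $\C^r$ which agrees with $\hat f$ on $A_\nu$. By Nakayama's lemma $\II^\nu\subset(F_1,\dots,F_r)\subset\II$ near $A$. Hence there is a relatively compact neighborhood $U$ of $A$ such that $F$ is holomorphic near $\overline U$ and vanishes in $\overline U$ exactly on $A$. Over a sufficiently small ball about $0$, the map $F|_U$ is proper. This is (b).

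Now let a formal isomorphism from $(X,A)$ to $(X',A')$ be given, and let $l\ge1$. By Theorem \ref{thm:approx} there is a holomorphic map $\Phi$ to $X'$ which induces the given isomorphism $A_l\to A'_l$. At a point $p\in A$ the Zariski tangent space of $A_l$ is all of $T_pX$, and likewise for $A'_l$. So $\Phi$ is locally biholomorphic along $A$. It maps the compact set $A$ bijectively onto $A'$, and is therefore a biholomorphism of germs. Theorem \ref{thm:fiber} is proved.

For Theorem \ref{thm:normal} we expand along the normal bundle, using
$$\II^\mu/\II^{\mu+1}=\OO(S^\mu N^*).$$
Choose sections $s_1,\dots,s_r$ of $S^\mu N^*$ without common zeros off the zero section of $N$. Taking powers, we can make $\mu$ as large as we wish.

In case (1), the obstruction to lifting a section of $\II^\mu/\II^{j}$ to $\II^\mu/\II^{j+1}$ lies in $H^1(A,\OO(S^jN^*))$. For large $\mu$ these groups vanish for all $j>\mu$. So each $s_i$ is the initial term of a formal function $\hat f_i$. By the Nullstellensatz on the fibers of $N$ and the compactness of $A$, the ideal generated by the $s_i$ contains $\OO(S^\nu N^*)$ for large $\nu$. This is the condition of Definition \ref{def:cut}.

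In case (2), the $s_i$ cut out the zero section of $N$, and Definition \ref{def:cut} is invariant under formal isomorphisms. In both cases Theorem \ref{thm:fiber} completes the proof.

As an illustration, let $A$ be a Fano manifold and let $N^*$ be a direct sum of nef line bundles. These are semiample by the basepoint-free theorem, and $H^1(A,\OO(S^\mu N^*))=0$ for $\mu\geq0$ by Kodaira vanishing. Thus every embedding of $A$ with normal bundle $N$ satisfies the formal principle. For $A=\PP^1$ this is the sufficiency in Theorem \ref{thm:curves}.

\section{Examples of Rational Curves (Theorem \ref{thm:curves})}

It remains to construct two germs which are formally isomorphic but not biholomorphic, with normal bundle
$$N=\OO(a)\oplus\OO(-b)\oplus\OO(c_1)\oplus\dots\oplus\OO(c_m),\qquad a,b\ge1,\quad m\geq 0 .$$

Let $\vartheta(w)=e^w-1$. For $1/2<|w|<2$ and small $y$ put
$$\lambda(w,y)=\log\frac{\vartheta(w)}{w}+\log\Big(1+\frac{y}{\vartheta(w)}\Big),\qquad\text{so that } we^\lambda=\vartheta+y .$$
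We use two charts along $A=\PP^1$. Over $|w|<2$ the coordinates are $(w,y_0,t_0,z)$, with $z\in\C^m$. Over $1/2<|w|\le\infty$ they are
\begin{equation}\label{eq:infty}
(1/w,\ w^{-a}y_1,\ w^bt_1,\ w^{-c_1}z_1,\dots,w^{-c_m}z_m).
\end{equation}
For $\varepsilon\in\{0,1\}$ let $X_\varepsilon$ be the germ along $A$ obtained by gluing the charts by
\begin{equation}\label{eq:glue}
t_1=\frac{t_0}{1+\lambda t_0},\qquad
y_1=y_0+\varepsilon w\int_0^\lambda e^{\lambda-u}\frac{t_0}{1+ut_0}\,du,
\end{equation}
where $\lambda=\lambda(w,y_0)$. The normal bundle of $A$ in $X_0$ is $N$. Each $X_\varepsilon$ is a neighborhood of $A$ in a vector bundle over the threefold $Y_\varepsilon=\{z=0\}$.

Euler's divergent series $\mathfrak e(t)=\sum_{j\ge0}(-1)^jj!\,t^{j+1}$ satisfies $\mathfrak e+t^2\mathfrak e'=t$. Keeping $w$ and $z$ fixed, define
\begin{align*}
\wt y_0&=y_0+(\vartheta+y_0)\,\mathfrak e(t_0),&1/\wt t_0&=1/t_0-\log(1+\mathfrak e(t_0)),\\
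\wt y_1&=y_1+w\,\mathfrak e(t_1),&\wt t_1&=t_1 .
\end{align*}
These are formal coordinate changes in the two charts, also at $w=\infty$ because $a,b\ge1$.

We claim that they turn the gluing of $X_1$ into that of $X_0$. First, $\lambda(w,\wt y_0)=\lambda(w,y_0)+\log(1+\mathfrak e(t_0))$, which gives $1/\wt t_1=1/\wt t_0+\lambda(w,\wt y_0)$. Second, with $t(u)=t_0/(1+ut_0)$ we have
$$\frac{d}{du}\big(e^{\lambda-u}\mathfrak e(t(u))\big)=-e^{\lambda-u}t(u).$$
So \eqref{eq:glue} with $\varepsilon=1$ becomes $y_1-y_0=we^\lambda\mathfrak e(t_0)-w\mathfrak e(t_1)$, which says that $\wt y_1=\wt y_0$. We have thus obtained a formal isomorphism $\Psi$ from $X_1$ to $X_0$.

We distinguish the two germs by their vector fields, which we expand in powers of $t$. Let $\mathcal R$ be the ring of formal series $\sum_{j\geq 0}\phi_j(w)y^j$ with $\phi_j$ holomorphic on $1/2<|w|<2$. Let $\mathcal R_0$ be the subring where all $\phi_j$ extend to $|w|<2$. Let $\mathcal R_1$ be the subring where they extend to $1/2<|w|<\infty$ and satisfy $\phi_j=O(|w|^{C-j})$ at infinity, for some $C$ independent of $j$. An element of $\mathcal R$ is called \emph{convergent} if it converges near $\{|w|=1,\,y=0\}$.

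\begin{lem}\label{lem:expand}
Let $u_i\in\mathcal R_i((t))$ for $i=0,1$, let $c\in\mathcal R$ be convergent, and assume
$$u_1\big(t/(1+\lambda t)\big)-u_0(t)=c .$$
Then $u_0$ and $u_1$ are polynomials in $1/t$ with convergent coefficients. If $c=0$, then $u_0=u_1\in\C[w,y]$.
\end{lem}

\begin{proof}
We need three facts.

(i) $\mathcal R_0\cap\mathcal R_1=\C[w,y]$. This is Liouville's theorem.

(ii) If $v_i\in\mathcal R_i$ and $v_1-v_0$ is convergent, then so are $v_0$ and $v_1$. Indeed, for $j>C$ the coefficients of $y^j$ in $v_0$ and $v_1$ are, up to sign, the two Laurent parts of the coefficient in $v_1-v_0$, and Cauchy's estimates apply.

(iii) If $P\in\C[w,y]$ and $\lambda P\in\mathcal R_0+\mathcal R_1$, then $P=0$. To see this, apply $\Res=\frac1{2\pi i}\oint_{|w|=1}dw$ to each coefficient. It annihilates $\mathcal R_0$ and maps $\mathcal R_1$ into $\C[y]$. With $Q=\int_0^wP\,dw$, integration by parts gives
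$$\Res(\lambda P)=-\Res\Big(Q\cdot\Big(\frac{\vartheta'}{\vartheta+y}-\frac1w\Big)\Big)=-Q\big(\log(1-y),y\big).$$
Since $\log(1-y)$ is transcendental over $\C(y)$ and $Q(0,y)=0$, this is a polynomial only if $Q=0$.

Now let $c=0$ and $(u_0,u_1)\neq0$, and let $t^j$ be the lowest power that occurs. Its two coefficients agree, so by (i) they equal a polynomial $P\ne0$. Comparing coefficients of $t^{j+1}$ gives $j\lambda P\in\mathcal R_0+\mathcal R_1$, and hence $j=0$ by (iii). The pair $(u_0-P,u_1-P)$ is a solution of positive order, so it is zero.

For general $c$, the substitution is $1/t\mapsto1/t+\lambda$. It preserves both $\mathcal R[1/t]$ and $t\mathcal R[[t]]$. So the parts of positive order solve the homogeneous equation and vanish. The remaining coefficients converge by (ii) and descending induction on the power of $1/t$.
\end{proof}

Let $\xi$ be a formal vector field on $X_0$ along $A$. Suppose that it is homogeneous with respect to scalar multiplication in $z$. Then $\xi(w)$, $\xi(y)$, $\xi(z_j)$ and $\xi(1/t_i)$ are polynomials in $z$. By \eqref{eq:infty}, their coefficients in the $i$-th chart lie in $\mathcal R_i((t_i))$. The first three are the same in both charts, so by Lemma \ref{lem:expand} they belong to $\C[w,y,z]$. Next,
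$$\xi(1/t_1)-\xi(1/t_0)=\lambda_w\,\xi(w)+\lambda_y\,\xi(y),$$
and the lemma shows that $\xi$ converges near the circle $|w|=1$ in $A$. The maximum principle on the two discs bounded by this circle gives convergence along all of $A$. Thus:
\begin{equation}\label{eq:conv}
\text{every homogeneous formal vector field on $X_0$ converges.}
\end{equation}

\begin{lem}\label{lem:none}
A holomorphic vector field $\eta$ on $Y_1$ which vanishes to second order along $A$ is zero.
\end{lem}

\begin{proof}
Let $\xi=\Psi_*\eta$ on $Y_0$. As just seen, $P=\xi(w)$ and $Q=\xi(y)$ lie in $\C[w,y]$, and they are divisible by $y^2$. A monomial $w^iy^j$ is holomorphic in the chart \eqref{eq:infty} only if $i+aj\le0$. Applied to $\xi(1/w)=-P/w^2$, this leaves only $P=cy^2$, with $c=0$ unless $a=1$. Now consider
$$\xi(w^{-a}y)=w^{-a}Q-aw^{-a-1}yP .$$
For $a=1$ the term $-cw^{-2}y^3$ is not holomorphic and cannot cancel against $w^{-1}Q$. So $P=0$ in all cases. No monomial of $w^{-a}Q$ is holomorphic either, so $Q=0$.

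Hence $\eta$ annihilates $w$ and $\wt y_1$, that is,
$$\eta(y_1)=-w\,\mathfrak e'(t_1)\,\eta(t_1).$$
If $\eta\ne0$, then $\eta(t_1)\neq0$. At the point $w=1$ of $A$, the power series $\mathfrak e'$ is then a quotient of convergent series. So it converges, which is false.
\end{proof}

For a germ $X$ along $A$ with tangent sheaf $\Theta$, let
$$J(X)\subset\hat J(X)\subset H^0(A,\II^2\Theta/\II^3\Theta)$$
be the spaces of $2$-jets of holomorphic, respectively formal, vector fields that vanish to second order along $A$. They are finite-dimensional. Only finitely many homogeneous components of a formal vector field on $X_0$ contribute to its $2$-jet. So $J(X_0)=\hat J(X_0)$ by \eqref{eq:conv}.

The vector field $t_0^2\,\partial/\partial t_0=t_1^2\,\partial/\partial t_1$ is holomorphic on $X_0$. Its pull-back by $\Psi$ is tangent to $Y_1$ and has a non-zero $2$-jet there. Suppose that a holomorphic vector field on $X_1$ had the same $2$-jet. Restricting it to $Y_1$ and applying the bundle projection would give a vector field contradicting Lemma \ref{lem:none}. Therefore
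$$\dim J(X_1)<\dim\hat J(X_1)=\dim\hat J(X_0)=\dim J(X_0).$$
The germs $X_0$ and $X_1$ are not biholomorphic, and Theorem \ref{thm:curves} is proved.

\section{A Remark on Normal Spaces}

The convergence of formal contractions extends to singular spaces by desingularization. Let $X$ be normal and let the compact analytic set $A$ be cut out by formal functions. Let $\pi:M\to X$ be a desingularization of a neighborhood of $A$, and let $\II'$ be the ideal sheaf of $A'=\pi^{-1}(A)$. Then $\II'^{\,j}\subset\II\OO_M\subset\II'$ for some $j$. Local representatives of $\hat f$ of high order generate ideals containing $\II^\nu$, so their pull-backs generate ideals containing $\II'^{\,j\nu}$. Hence $A'$ is cut out by the formal functions $\pi^*\hat f_i$.

Section 7 gives a holomorphic map to $\C^r$ on a neighborhood of $A'$ with zero set $A'$. Since $\pi$ is proper and $X$ is normal, it descends to a neighborhood of $A$. Its restriction to a suitable smaller neighborhood is proper over a ball. The converse follows from the Nullstellensatz as before, and we obtain:

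\begin{thm}
A compact analytic subset of a normal complex space is a fiber of a proper holomorphic map on a neighborhood if and only if it is cut out by formal functions.
\end{thm}

\end{document}
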